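\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{Four-colourable products with a factor of large fractional chromatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $n\ge4$ we construct graphs $G$ and $H$, each with $n^{O(n^2)}$ vertices, such that $G$ has fractional chromatic number at least $n$, $H$ has chromatic number at least $n$, and $\chi(G\times H)=4$. This answers a question of Zhu. Four colours is best possible, $H$ cannot also have large fractional chromatic number, and $n^{\Omega(n)}$ vertices are necessary. We also determine all graphs $K$ that can take the place of $K_4$ as the target. There are graphs $G$ and $H$ of arbitrarily large chromatic number with $G\times H\to K$ if and only if some generalized Mycielski graph of an odd cycle is homomorphic to $K$.
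\end{abstract}

\section{Introduction}

Graphs in this paper are finite and have no loops. In the \emph{product} $G\times H$, whose vertex set is $V(G)\times V(H)$, we have $(x,y)\sim(x',y')$ exactly when $x\sim x'$ in $G$ and $y\sim y'$ in $H$. We write $G\to K$ if there is a homomorphism from $G$ to $K$. The fractional chromatic number is denoted by $\chi_f$, and $[n]=\{1,\ldots,n\}$.

Hedetniemi \cite{Hed} conjectured that $G\times H$ is $c$-colourable only if one of its factors is. El-Zahar and Sauer \cite{ES} proved this for $c=3$, and Zhu \cite{Zhu-frac} proved that $\chi_f(G\times H)=\min\{\chi_f(G),\chi_f(H)\}$ for all $G$ and $H$. Shitov \cite{Shitov} disproved the conjecture for very large $c$. Zhu \cite{Zhu-small} found a counterexample with $c=125$, and the value of $c$ was then lowered to $13$ by Tardif \cite{T13}, to $5$ by Wrochna \cite{W5}, and to $4$ by Tardif \cite{T4}.

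The examples of Shitov and Zhu have the additional property that $\chi_f(G)>c$. The extent to which the conjecture fails, without and with this property, is measured by the functions
\begin{align*}
f(n)&=\min\{\chi(G\times H):\ \chi(G)\ge n,\ \chi(H)\ge n\},\\
\psi(n)&=\min\{\chi(G\times H):\ \chi_f(G)\ge n,\ \chi(H)\ge n\},
\end{align*}
introduced in \cite{PR} and \cite{Zhu-frac}, respectively. By the theorem of El-Zahar and Sauer, $4\le f(n)\le\psi(n)$ for $n\ge4$. Following work of He and Wigderson \cite{HW}, Zhu \cite{Zhu-PR,Zhu-small} showed that $\psi(n)\le(1/2+o(1))n$. He asked in \cite{Zhu-small} whether $\psi$ is bounded and, if so, what the least bound is.

For $f$, a decisive step was recently taken by Raanes \cite{Raanes}, whose preprint states that $f(n)\le4$. Zeiss \cite[Section 3.1]{Zeiss} reports a gap in the argument, together with a correction that gives $f(n)\le5$. Both of Raanes's factors are generalized Borsuk graphs. Their chromatic numbers are estimated topologically, and his paper gives no bound on $\psi$ or on the number of vertices.

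We prove that
\[
f(n)=\psi(n)=4\qquad\text{for all }n\ge4,
\]
and that this is witnessed by graphs with $n^{O(n^2)}$ vertices (Theorem \ref{thm-main}). Any witness for $\psi(n)=4$ needs $n^{\Omega(n)}$ vertices (Proposition \ref{prop-lower}). We then characterize the graphs $K$ for which $G\times H\to K$ is possible with both $\chi(G)$ and $\chi(H)$ arbitrarily large (Theorem \ref{thm-targets}). For each such $K$, one can again make $\chi_f(G)$ arbitrarily large.

Two features of our constructions already appear in \cite{Raanes}: one factor is a Borsuk graph, and the colour of a vertex of the product is read off from a sign and an angle. Raanes obtains these from an existence theorem for equivariant maps. We use different graphs for the other factor and define the sign and the angle directly. No result of \cite{Raanes} is used.

\section{Borsuk graph}

We use the following finite version of the Borsuk graph. For integers $n\ge2$ and $m\ge1$, let $B(n,m)$ have vertex set
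\[
\{y\in\Z^n:\ |y_1|+\cdots+|y_n|=m\},
\]
with $y\sim y'$ if $|y_j+y'_j|\le1$ for all $j$. The next lemma is standard, and we include its proof.

\begin{lemma}\label{lem-borsuk}
$\chi(B(n,m))>n$.
\end{lemma}
\begin{proof}
Let $S=\{z\in\R^n:\|z\|_1=m\}$. For each $z\in S$ there is a vertex $y$ with $\|y-z\|_\infty<1$: round each $|z_j|$ up or down so that the sum remains $m$, and keep the signs. Given an $n$-colouring, let $U_i$ be the set of $z\in S$ for which some such $y$ has colour $i$. These $n$ open sets cover the $(n-1)$-sphere $S$. By the Lusternik--Schnirelmann form of the Borsuk--Ulam theorem (see \cite{Mat}), one of them contains a pair $z,-z$. The corresponding vertices $y,y'$ have the same colour and satisfy $\|y+y'\|_\infty<2$, so they are adjacent.
\end{proof}

For $y\in\R^n$, the numbers
\[
t_j(y)=|y_1|+\cdots+|y_j|\qquad(0\le j\le n)
\]
are called the \emph{cut points} of $y$. As in the Hobby--Rice theorem \cite{HR}, a vertex $y$ of $B(n,m)$ is viewed as a division of $[0,m]$ into $n$ intervals, the $j$th of which carries the sign of $y_j$.

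\begin{observation}\label{ob-cut}
If $y\sim y'$ in $B(n,m)$, then $|t_j(y)-t_j(y')|\le n$ for all $j$. If moreover $|y_j|\ge2$, then $y_j$ and $y'_j$ have opposite signs.
\end{observation}

\section{Construction of the two factors}

Fix $n\ge4$. Let $k=3n$ and $d=2n+2$, and let $p$ be a prime with
\[
(6k)^4\le p\le2(6k)^4.
\]
For $c\in[p]$, let $v_c\in\{0,\ldots,p-1\}^d$ be congruent to $(1,c,\ldots,c^{d-1})$ modulo $p$. Any $d$ of these vectors are linearly independent over $\R$, since their determinant is nonzero modulo $p$. So any $d$ of them can be given prescribed values by a linear function. We first choose values that no linear function matches, even approximately and modulo $1$, on many more of them. Let $\|\alpha\|$ denote the distance from $\alpha\in\R$ to the nearest integer.

\begin{lemma}\label{lem-theta}
There are $\theta_1,\ldots,\theta_p\in\{0,\ldots,p-1\}$ such that for all $a\in[p-1]$ and $\xi\in\R^d$, fewer than $\sqrt p$ indices $c\in[p]$ satisfy
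\begin{equation}\label{eq-res}
\|a\theta_c/p+\langle\xi,v_c\rangle\|<\frac1{4p}.
\end{equation}
\end{lemma}
\begin{proof}
Choose the $\theta_c$ independently and uniformly at random. Round the coordinates of $\xi$ to the nearest multiples of $p^{-4}$ and reduce them modulo $1$. This gives one of $p^{4d}$ vectors $\xi'$. As $dp\cdot p^{-4}\le1/(4p)$, inequality (\ref{eq-res}) implies $\|a\theta_c/p+\langle\xi',v_c\rangle\|<1/(2p)$. For fixed $a$, $\xi'$ and $c$, this holds for at most one value of $\theta_c$. Hence, for fixed $a$ and $\xi'$, it holds for $t=\lceil\sqrt p\,\rceil$ or more indices with probability at most
\[
\binom pt p^{-t}\le\frac1{t!}\le t^{-t/2}\le p^{-t/4}\le p^{-4d-1}.
\]
There are fewer than $p^{4d+1}$ pairs $(a,\xi')$, so the lemma follows.
\end{proof}

Fix such $\theta_1,\ldots,\theta_p$. Consider the group $\Gamma=\Z_p\times\Z^{dk}$, where the $dk$ integer coordinates are divided into $k$ blocks of size $d$. Put
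\[
\tau=\Bigl(\frac{p-1}2,0\Bigr)\in\Gamma,\qquad
\Lambda=\{(a,\mu)\in\Gamma:\ \|\mu\|_\infty\le p^4\}.
\]
Let $W$ be the set of nonempty words of length at most $k$ over the alphabet $[p]$. If $w\in W$ has length $i$ and last letter $c$, let $s_w\in\Gamma$ have $\theta_c$ as its $\Z_p$-coordinate, $v_c$ in the $i$th block, and $0$ in the other blocks. The two graphs are as follows.
\begin{enumerate}
\item[(1)] $G$ has vertex set $W\times\Lambda$. Its edges are the pairs $(w,\lambda)(w',\lambda')$ such that $w$ is a proper prefix of $w'$ and
\[
\lambda'=\lambda+\tau+\nu s_w\quad\text{for some integer $\nu$ with $|\nu|<p^2$.}
\]
\item[(2)] $H=B(n,m)$, where $m=\ell p^k$ and $\ell=p^{2d+6}$.
\end{enumerate}

\begin{theorem}\label{thm-main}
The graphs $G$ and $H$ have $n^{O(n^2)}$ vertices, and
\[
\chi_f(G)\ge n,\qquad\chi(H)>n,\qquad\chi(G\times H)=4.
\]
In particular, $f(n)=\psi(n)=4$ for every $n\ge4$.
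\end{theorem}
\begin{proof}
We have $|V(G)|\le kp^{k+1}(2p^4+1)^{dk}$ and $|V(H)|\le(2m+1)^n$, and both bounds are $n^{O(n^2)}$. Lemma \ref{lem-borsuk} gives $\chi(H)>n$. In steps (1) and (2) below we show that $\chi_f(G)\ge n$, which implies $\chi(G\times H)\ge4$ by \cite{ES}. In steps (3) and (4) we colour the product.

\medskip
(1) For $w\in W$ and $\lambda\in\Gamma$, let $L_w(\lambda)=\{\lambda+\nu s_w:0\le\nu<p^2\}$. This set has $p^2$ elements, and each element of $\Gamma$ lies in $L_w(\lambda)$ for exactly $p^2$ values of $\lambda$. For a finite set $Z\subseteq\Gamma$, define $D_{w,Z}:\Gamma\to\R$ by
\[
D_{w,Z}(\lambda)=p^{-2}\bigl(|L_w(\lambda+\tau)\cap Z|-|L_w(\lambda)\cap Z|\bigr).
\]
For $e=1,2$, let $\Lambda_e=\{(a,\mu)\in\Gamma:\|\mu\|_\infty\le p^4+ep^3\}$. Then $|\Lambda_1|\le|\Lambda_2|\le(1+2/p)^{dk}|\Lambda|\le2|\Lambda|$. We claim that for every $Z\subseteq\Lambda_1$ and every word $u$ of length less than $k$, possibly empty,
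\begin{equation}\label{eq-mix}
\frac1p\sum_{c\in[p]}\|D_{uc,Z}\|_1\le\frac{|\Lambda|}k.
\end{equation}

At a character $\omega$ of $\Gamma$, the Fourier transform of $D_{uc,Z}$ equals that of the indicator function of $Z$ multiplied by $(\omega(\tau)-1)E_c(\omega)$, where
\[
E_c(\omega)=p^{-2}\sum_{\nu=0}^{p^2-1}\omega(s_{uc})^\nu.
\]
If $\omega$ is trivial on $\Z_p$, then $\omega(\tau)-1=0$. Otherwise $\omega(s_{uc})=\exp(2\pi\mathrm{i}\alpha_c)$, where $\alpha_c=a\theta_c/p+\langle\xi,v_c\rangle$ for some $a\in[p-1]$ and $\xi\in\R^d$ that do not depend on $c$. If (\ref{eq-res}) fails for $c$, summing the geometric series gives $|E_c(\omega)|\le1/(2p^2\|\alpha_c\|)\le2/p$. So $\sum_c|E_c(\omega)|^2\le\sqrt p+4/p\le2\sqrt p$ by Lemma \ref{lem-theta}. Parseval's identity now yields
\[
\sum_{c\in[p]}\|D_{uc,Z}\|_2^2\le8\sqrt p\,|Z|\le16\sqrt p\,|\Lambda|.
\]
Each $D_{uc,Z}$ vanishes outside $\Lambda_2$. By the Cauchy--Schwarz inequality, the left side of (\ref{eq-mix}) is at most $(2|\Lambda|\cdot16p^{-1/2}|\Lambda|)^{1/2}\le6p^{-1/4}|\Lambda|\le|\Lambda|/k$, as claimed.

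\medskip
(2) Give the vertex $(w,\lambda)$ weight $p^{-|w|}/|\Lambda|$, where $|w|$ is the length of $w$. The total weight is $k=3n$. To prove $\chi_f(G)\ge n$, it suffices to show that every independent set $A$ of $G$ has weight at most $3$.

For $w\in W$, let
\[
A_w=\{\lambda:(w,\lambda)\in A\},\qquad
N_w=\{\lambda+\tau+\nu s_w:\ \lambda\in A_w,\ |\nu|<p^2\}.
\]
Let $Z_w\subseteq\Lambda_1$ be the union of the sets $N_u$ over all nonempty prefixes $u$ of $w$, including $w$ itself. For the empty word this union is empty.

Let $w=uc\in W$. As $A$ is independent, $A_w\cap Z_u=\emptyset$. Hence for every $\lambda\in\Gamma$,
\[
|L_w(\lambda)\cap A_w|\le|L_w(\lambda)\setminus Z_u|
=|L_w(\lambda+\tau)\setminus Z_u|+p^2D_{w,Z_u}(\lambda).
\]
If $L_w(\lambda)$ meets $A_w$, then $L_w(\lambda+\tau)\subseteq N_w$. Summing over these $\lambda$ and dividing by $p^2$, we obtain
\begin{equation}\label{eq-tel}
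|A_w|\le|N_w\setminus Z_u|+\|D_{w,Z_u}\|_1=|Z_w|-|Z_u|+\|D_{w,Z_u}\|_1.
\end{equation}
Choose a word of length $k$ uniformly at random, add up (\ref{eq-tel}) over its $k$ nonempty prefixes, and take expectations. The left side becomes $|\Lambda|$ times the weight of $A$. On the right, the differences telescope to at most $|\Lambda_1|\le2|\Lambda|$. The remaining terms contribute at most $|\Lambda|$, by (\ref{eq-mix}). So $A$ has weight at most $3$.

\medskip
(3) Assign closed intervals to words as follows. The empty word gets $[0,m]$, and $I_{u1},\ldots,I_{up}$ are obtained by dividing $I_u$ into $p$ equal parts. For $w\in W$, the ends of $I_w$ are multiples of $\ell$. In this step we define, for each $y\in V(H)$, a group homomorphism $h_y:\Gamma\to\R/\Z$ such that
\begin{enumerate}
\item[(a)] $h_y(\tau)=\frac12-\frac1{2p}$;
\item[(b)] $h_y(s_w)=0$ whenever $I_w$ is within distance $2n$ of a cut point of $y$;
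\item[(c)] $\|h_y(\lambda)-h_{y'}(\lambda)\|\le1/p$ whenever $y\sim y'$ and $\lambda\in\Lambda$.
\end{enumerate}

Let $P$ be a set of at most $n+1$ real numbers. For each $i\in[k]$, at most $2n+2=d$ words $w$ of length $i$ satisfy $I_w\cap P\ne\emptyset$. Choose a set of exactly $d$ letters containing their last letters, and solve the $d$ equations $\langle\gamma_i,v_c\rangle=-\theta_c/p$, where $c$ runs through this set. The determinant is a nonzero integer, so Cramer's rule gives $\|\gamma_i\|_\infty\le d!\,p^{d-1}\le p^{2d}$. Fix one resulting vector $\gamma_P=(\gamma_1,\ldots,\gamma_k)\in\R^{dk}$ for each $P$.

For $y\in V(H)$ and a real number $b\in[-\ell/4,\ell/4]$, let $P(y,b)$ be the set obtained by rounding each of $t_0(y)+b,\ldots,t_n(y)+b$ to the nearest multiple of $\ell$, with ties rounded up. Let $\gamma(y)$ be the mean of $\gamma_{P(y,b)}$ for uniformly distributed $b$, and define
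\[
h_y(a,\mu)=a/p+\langle\gamma(y),\mu\rangle\pmod1.
\]
Property (a) is immediate.

Suppose $I_w$ is within distance $2n$ of $t_j(y)$. For every $b$, the distance from $t_j(y)+b$ to $I_w$ is less than $\ell/2$, so this number is rounded to a point of $I_w$. Thus every $\gamma_{P(y,b)}$ satisfies the linear equation belonging to $w$, and so does their mean. This proves (b).

Suppose $y\sim y'$. By Observation \ref{ob-cut}, for each $j$, the numbers $t_j(y)+b$ and $t_j(y')+b$ are rounded differently only for $b$ in a set of measure at most $n$. So $P(y,b)\ne P(y',b)$ with probability at most $2n(n+1)/\ell\le4n^2/\ell$, and $\|\gamma(y)-\gamma(y')\|_\infty\le8n^2p^{2d}/\ell$. Since $8n^2dk\le p$, for $(a,\mu)\in\Lambda$ we have
\[
|\langle\gamma(y)-\gamma(y'),\mu\rangle|\le dkp^4\cdot8n^2p^{2d}/\ell\le1/p.
\]
This proves (c).

\medskip
(4) Call a pair $(w,y)\in W\times V(H)$ \emph{cut} if $I_w$ is within distance $n$ of a cut point of $y$. If it is not cut, then
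\begin{equation}\label{eq-inside}
I_w\subseteq(t_{j-1}(y)+n,\ t_j(y)-n)
\end{equation}
for a unique $j$. In that case we call the pair \emph{positive} or \emph{negative} according to the sign of $y_j$. Give the vertex $((w,\lambda),y)$ of $G\times H$ colour $4$ if $(w,y)$ is positive. Otherwise give it the colour $i\in[3]$ for which $h_y(\lambda)\in[\frac{i-1}3,\frac i3)$.

Consider adjacent vertices $((w,\lambda),y)$ and $((w',\lambda'),y')$, where $w$ is a proper prefix of $w'$. Then $I_{w'}\subseteq I_w$.

\smallskip\noindent
{\bf Case 1} Neither $(w,y)$ nor $(w',y')$ is cut.

Let $j$ be as in (\ref{eq-inside}). By Observation \ref{ob-cut}, $I_{w'}\subseteq(t_{j-1}(y'),t_j(y'))$, and $y_j$ and $y'_j$ have opposite signs. So exactly one of the two vertices has colour $4$.

\smallskip\noindent
{\bf Case 2} At least one of $(w,y)$ and $(w',y')$ is cut.

At most one of the two vertices has colour $4$, and we may assume that neither does. By Observation \ref{ob-cut}, $I_w$ is within distance $2n$ of a cut point of $y$. As $\lambda'=\lambda+\tau+\nu s_w$, properties (a) and (b) give $h_y(\lambda')-h_y(\lambda)=\frac12-\frac1{2p}$. By (c),
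\[
\|h_{y'}(\lambda')-h_y(\lambda)\|\ge\frac12-\frac3{2p}>\frac13.
\]
So the two colours are different. Hence $\chi(G\times H)\le4$.
\end{proof}

\section{Other target graphs}

Let $r\ge1$ and let $q\ge3$ be odd. The \emph{generalized Mycielski graph} $M_r(C_q)$ has vertex set $V(C_q)\times\{0,\ldots,r-1\}$ together with one more vertex, the \emph{apex}. We have $(v,i)\sim(v',i')$ if $v\sim v'$ in $C_q$ and either $|i-i'|=1$ or $i=i'=0$. The apex is adjacent to all the vertices $(v,r-1)$. For example, $M_1(C_3)=K_4$, and $M_2(C_5)$ is the Gr\"otzsch graph.

\begin{theorem}\label{thm-targets}
For a graph $K$, the following are equivalent.
\begin{enumerate}
\item[(i)] $M_r(C_q)\to K$ for some $r\ge1$ and some odd $q\ge3$.
\item[(ii)] For every $n$ there are graphs $G,H$ with $\chi_f(G)\ge n$, $\chi(H)\ge n$ and $G\times H\to K$.
\item[(iii)] There are graphs $G,H$ with $\chi(G),\chi(H)>2|V(K)|^2$ and $G\times H\to K$.
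\end{enumerate}
\end{theorem}

Clearly (ii) implies (iii). We prove the other two implications in turn.

\subsection*{Proof that (i) implies (ii)}

The colouring of Section 3 changes abruptly at the cut points. Here the sign has to change gradually, in the sense of the following lemma.

\begin{lemma}\label{lem-myc}
Let $X$ be a graph and let $\sigma,h:V(X)\to\R$. Suppose the ends of each edge can be named $u,u'$ so that $|\sigma(u)+\sigma(u')|<1/2$ and
\[
|\sigma(u)|=r+2\quad\text{or}\quad|h(u')-h(u)-1|\le1/q.
\]
Then $X\to M_r(C_q)$.
\end{lemma}
\begin{proof}
Let the \emph{level} $i(u)\ge0$ be an even integer nearest to $|\sigma(u)|$ if $\sigma(u)\ge-1/2$, and an odd integer nearest to $|\sigma(u)|$ otherwise. Consider an edge $uu'$. The two values of $\sigma$ are not both less than $-1/2$. If both are at least $-1/2$, then both are less than $1$, and both levels are $0$. In the remaining case the levels have different parities and differ by at most $5/2$, so they differ by $1$.

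Represent $C_q$ on $\Z_q$, with two elements adjacent if they differ by $(q\pm1)/2$. Let $v(u)=\lfloor qh(u)/2\rfloor\bmod q$. Then $|h(u')-h(u)-1|\le1/q$ implies $v(u)\sim v(u')$. Map $u$ to $(v(u),i(u))$ if $i(u)<r$. If $i(u)\ge r$, map $u$ to the apex when $i(u)-r$ is even, and to $(0,r-1)$ when it is odd.

If both ends of an edge have level less than $r$, then $|\sigma(u)|\le r$, so $v(u)\sim v(u')$ and the edge is preserved. Otherwise one end goes to the apex and the other to a vertex $(v,r-1)$.
\end{proof}

The first factor will be a Specker graph (see \cite{EH}). For integers $k>g\ge1$, let $S_N(k,g)$ have the $k$-subsets of $[N]$ as vertices. The \emph{pattern} of a pair $(x,x')$ of disjoint sets of integers is obtained by listing $x\cup x'$ in increasing order, writing $0$ for each element of $x$ and $1$ for each element of $x'$. We call $(x,x')$ an \emph{arc} if its pattern is $1^g(10)^{k-g}0^g$. Two vertices are adjacent if they form an arc in some order. The next proof is the weak-limit argument that Kalton \cite{Kalton} used for interlacing graphs.

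\begin{lemma}\label{lem-specker}
For fixed $k$ and $g$, $\chi_f(S_N(k,g))$ is unbounded as $N\to\infty$.
\end{lemma}
\begin{proof}
Suppose $\chi_f(S_N(k,g))\le n$ for all $N$, where $n\ge2$. For each $N$ there is a random independent set containing every vertex with probability exactly $1/n$. Centring and normalizing the indicator variables gives unit vectors $e(x)$ with
\begin{equation}\label{eq-vec}
\langle e(x),e(x')\rangle\le-1/(n-1)
\end{equation}
for every arc $(x,x')$. Taking a subsequential limit of the Gram matrices, we get such vectors in a Hilbert space for all $k$-sets $x$ of positive integers simultaneously.

Fix a nonprincipal ultrafilter on the positive integers. For $|x|=k-1,\ldots,0$ in turn, let $e(x)$ be the weak limit of $e(x\cup\{t\})$ as $t\to\infty$ along the ultrafilter. We claim that (\ref{eq-vec}) holds whenever the pattern of $(x,x')$ is a prefix of $1^g(10)^{k-g}0^g$. This follows by downward induction on the length of the prefix: add a large $t$ to $x$ or to $x'$, as the next symbol dictates, and take the limit in $t$. For the empty prefix we get $\|e(\emptyset)\|^2<0$, a contradiction.
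\end{proof}

Each cut point will give a function on $S_N(k,g)$ that increases by about $1$ along an arc, provided its absolute value is not too large. The next lemma merges $n$ such functions into one.

\begin{lemma}\label{lem-merge}
For all $n,R\ge1$ and $\varepsilon>0$, there are a number $L_0\ge R$ and a continuous function $F:\R^n\to\R$ with the following property. Suppose $u,u'\in\R^n$ satisfy
\begin{itemize}
\item $|u'_j-u_j|\le2$ for every $j$;
\item $|u'_j-u_j-1|\le\varepsilon$ for every $j$ with $|u_j|\le L_0$;
\item $|u_j|\le R$ for some $j$.
\end{itemize}
Then $|F(u')-F(u)-1|\le2\varepsilon$.
\end{lemma}
\begin{proof}
We define bounded continuous functions $F_0=0,F_1,\ldots,F_n=F$. Given $F_{j-1}$, put $R_j=\max\{R+2,\sup|F_{j-1}|\}$ and $\rho_j(t)=\max\{|t|,R_j\}$, and let
\begin{align*}
\beta_j(t)&=\max\Bigl\{0,\ 1-\frac{\varepsilon}{6n}\ln\frac{\rho_j(t)}{R_j}\Bigr\},\\
F_j(u)&=\beta_j(u_j)u_j+(1-\beta_j(u_j))F_{j-1}(u).
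\end{align*}
Each $\beta_j$ has compact support. Choose $L_0$ so that $[-L_0,L_0]$ contains all these supports.

Let $u,u'$ be as in the statement, and write $\beta=\beta_j(u_j)$ and $\beta'=\beta_j(u'_j)$. Then
\begin{align*}
F_j(u')-F_j(u)={}&\beta(u'_j-u_j)+(1-\beta)\bigl(F_{j-1}(u')-F_{j-1}(u)\bigr)\\
&+(\beta'-\beta)\bigl(u'_j-F_{j-1}(u')\bigr).
\end{align*}
With $\rho=\min\{\rho_j(u_j),\rho_j(u'_j)\}$, we have $|\beta'-\beta|\le\varepsilon/(3n\rho)$ and $|u'_j-F_{j-1}(u')|\le\rho+2+R_j\le3\rho$. So the last term has absolute value at most $\varepsilon/n$.

Choose $j_0$ with $|u_{j_0}|\le R$. For $j=j_0$ we have $\beta=\beta'=1$, so $F_j(u')-F_j(u)$ is within $\varepsilon$ of $1$. For $j>j_0$, either $\beta=0$ or $|u'_j-u_j-1|\le\varepsilon$. By induction, $F_j(u')-F_j(u)$ is within $\varepsilon+(j-j_0)\varepsilon/n$ of $1$.
\end{proof}

Now assume $M_r(C_q)\to K$, and let $n\ge2$. Apply Lemma \ref{lem-merge} with $R=4n(r+2)$ and $\varepsilon=1/(3q)$. Choose an integer $L>L_0+1$, and put $g=3q$ and $k=2Lg$. By Lemma \ref{lem-specker}, there is an $N$ for which $G=S_N(k,g)$ has $\chi_f(G)\ge n$.

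For $x\in V(G)$ and $t\in[0,1]$, let
\[
u_x(t)=-L+\frac1g\sum_{e\in x}\operatorname{length}\bigl([e-1,e]\cap[0,Nt]\bigr).
\]
This function is continuous and nondecreasing, with $u_x(0)=-L$ and $u_x(1)=L$. Let $(x,x')$ be an arc. Over the part $1^g$ of the pattern, $u_{x'}-u_x$ rises from $0$ to $1$, while $u_x=-L$. It then stays in $[1,1+\varepsilon]$ until the part $0^g$, over which it falls to $0$, while $u_x\ge L-1$. Hence
\begin{equation}\label{eq-arc}
\begin{aligned}
&0\le u_{x'}(t)-u_x(t)\le2&&\text{for all }t,\\
&|u_{x'}(t)-u_x(t)-1|\le\varepsilon&&\text{if }|u_x(t)|\le L_0.
\end{aligned}
\end{equation}
Let $\bar u_x=\max\{-R,\min\{R,u_x\}\}$. For $z\in\R^n$ with $\|z\|_1=1$, define
\begin{align*}
\sigma(x,z)&=\frac{r+2}{2R}\sum_{j=1}^n\operatorname{sgn}(z_j)\bigl(\bar u_x(t_j(z))-\bar u_x(t_{j-1}(z))\bigr),\\
h(x,z)&=F\bigl(u_x(t_1(z)),\ldots,u_x(t_n(z))\bigr).
\end{align*}
Both functions are continuous in $z$; for $\sigma$, note that the $j$th difference tends to $0$ with $z_j$. Moreover $\sigma$ is odd in $z$ and $h$ is even in $z$. Choose $m$ so large that, for every $x$, each of them changes by at most $\varepsilon$ when $z$ changes by at most $1/m$ in each coordinate. Let $H=B(n,m)$, so that $\chi(H)>n$.

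We apply Lemma \ref{lem-myc} to $G\times H$, with the values $\sigma(x,y/m)$ and $h(x,y/m)$ at the vertex $(x,y)$. Let $(x,x')$ be an arc, let $y\sim y'$, and put $z=y/m$ and $z'=y'/m$. By (\ref{eq-arc}), $0\le\bar u_{x'}-\bar u_x\le2$, so $|\sigma(x,z)-\sigma(x',z)|\le n(r+2)/R=1/4$. As $\|z+z'\|_\infty\le1/m$,
\[
|\sigma(x,z)+\sigma(x',z')|=|\sigma(x,z)-\sigma(x',-z')|\le1/4+\varepsilon<1/2.
\]
If $|u_x(t_j(z))|>R$ for every $j\in[n]$, then the sequence $\bar u_x(t_j(z))$, $0\le j\le n$, goes from $-R$ to $R$ in a single jump, so $|\sigma(x,z)|=r+2$. Otherwise (\ref{eq-arc}) and Lemma \ref{lem-merge} give $|h(x',z)-h(x,z)-1|\le2\varepsilon$, and therefore $|h(x',z')-h(x,z)-1|\le3\varepsilon=1/q$. Thus $G\times H\to M_r(C_q)\to K$. \qed

\subsection*{Proof that (iii) implies (i)}

This direction follows the approach of El-Zahar and Sauer \cite{ES}, expressed through the homotopy of walks used by Matsushita \cite{Matsushita} and Wrochna \cite{W-square}.

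A \emph{flip} changes one internal vertex of a walk so that the result is again a walk. To insert a \emph{spur} is to replace a term $u$ of a walk by $u,v,u$, where $v\sim u$. Two walks are \emph{equivalent} if they are related by a sequence of flips and of insertions and deletions of spurs. A closed walk is \emph{trivial} if it is equivalent to a walk of length $0$. Equivalence is preserved by concatenation and by homomorphisms.

The flip from $u,v,u,w$ to $u,w,u,w$ moves a spur from $u$ to the next vertex $w$. Repeating it, and finally flipping the tip of the spur, gives the following.

\begin{observation}\label{ob-spur}
Let $T$ be a walk ending at $u_0$, and let $O$ be a walk $u_0,u_1,u_0$. Any walk obtained by inserting a spur into $T$ can be turned into $TO$ by flips.
\end{observation}

The next lemma is a version of the description in \cite{STW} of homomorphisms from generalized Mycielski graphs by paths in exponential graphs.

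\begin{lemma}\label{lem-walk}
If $K$ has a closed walk $Q$ of odd length such that $QQ$ is trivial, then $K$ satisfies (i).
\end{lemma}
\begin{proof}
Let $Q$ begin with $u_0,u_1$, and let $O$ be the walk $u_0,u_1,u_0$. Fix a sequence of moves reducing $QQ$ to length $0$, and choose an odd $q\ge3$ such that all walks in the sequence have length at most $2q$. Append copies of $O$ to $Q$ to get a walk $Q'$ of length $q$. Then $Q'Q'$ also reduces to length $0$ through walks of length at most $2q$. Extend each of these walks to length $2q$ by appending copies of $O$. By Observation \ref{ob-spur}, there are closed walks
\[
Q'Q'=T_0,\ T_1,\ \ldots,\ T_r=O^q\qquad(r\ge1)
\]
in which consecutive members differ in at most one position. Regarding them as maps $\Z_{2q}\to V(K)$, we have $T_i(t)\sim T_{i+1}(t\pm1)$ for all $t$.

Represent $C_q$ on $\Z_q$ with $v\sim v\pm1$. Put $\phi(v,i)=T_i(t)$, where $t\equiv v\pmod q$ and $t\equiv i\pmod2$. Then $\phi(v,i)\sim\phi(v\pm1,i+1)$. The map $\phi(\cdot,0)$ is the closed walk $Q'$, and $\phi(\cdot,r)$ is constant. Sending the apex to this constant, we obtain a homomorphism $M_r(C_q)\to K$.
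\end{proof}

Let $\Phi:G\times H\to K$ be as in (iii). We may assume that $G$ and $H$ are connected. Fix edges $x_0x_1$ of $G$ and $y_0y_1$ of $H$. Since $\chi(G)>2|V(K)|^2$, the map $x\mapsto(\Phi(x,y_0),\Phi(x,y_1))$ is constant on some odd cycle $C$ of $G$. Let $A=PCP^{-1}$, where $P$ is a walk from $x_0$ to $C$. Define an odd closed walk $B$ at $y_0$ in $H$ symmetrically. By inserting spurs, we may assume that $A$ and $B$ have the same length $s$.

Let $O_G$ and $O_H$ be the walks $x_0,x_1,x_0,\ldots$ and $y_0,y_1,y_0,\ldots$ of length $2s$. We write a walk in $G\times H$ as a pair of walks of equal length.

The walk $\Phi(AA,O_H)$ is trivial. Indeed, deleting spurs reduces $(AA,O_H)$ to the walk whose first coordinate is $PCCP^{-1}$ and whose second coordinate alternates between $y_0$ and $y_1$. The image of the part over $CC$ alternates between two vertices of $K$, so it can be deleted. What remains is a walk followed by its reverse. By symmetry, $\Phi(O_G,BB)$ is trivial too.

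Inserting spurs turns $(AA,BB)$ into $(AAO_G,BBO_H)$. By Observation \ref{ob-spur}, flips in the second coordinate turn this into
\[
(AAO_G,\ O_HBB)=(AA,O_H)(O_G,BB).
\]
So $\Phi(AA,BB)$ is trivial, and Lemma \ref{lem-walk} applies to $Q=\Phi(A,B)$. Theorem \ref{thm-targets} follows. \qed

\section{Remarks and questions}

(1) The orders of the graphs in Theorem \ref{thm-main} cannot be reduced below $n^{\Omega(n)}$.

\begin{proposition}\label{prop-lower}
If $\chi_f(G)\ge n$, $\chi(H)\ge n$ and $\chi(G\times H)\le c<n$, then $|V(H)|\ge(n/c)^{\lceil n/c\rceil-1}$.
\end{proposition}
\begin{proof}
Let $\Phi$ be a proper $c$-colouring of $G\times H$. Say that $x\in V(G)$ is \emph{good} for $y\in V(H)$ if $\Phi(x,y)=\Phi(x',y)$ for some neighbour $x'$ of $x$. For fixed $x$, the map $\Phi(x,\cdot)$ properly colours the vertices for which $x$ is good. For fixed $y$, the map $\Phi(\cdot,y)$ properly colours the vertices that are not good for $y$.

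By linear programming duality, there is a probability distribution on $V(G)$ in which every independent set has probability at most $1/n$. A random vertex fails to be good for a given $y$ with probability at most $c/n$. Let $t=\lceil n/c\rceil-1$. If $|V(H)|(c/n)^t<1$, then some set of at most $t$ vertices of $G$ contains a good vertex for every $y$. This gives $\chi(H)\le ct<n$, a contradiction.
\end{proof}

We have not closed the gap between $n^{\Omega(n)}$ and $n^{O(n^2)}$. Our bound is of interest only for large $n$: for $n=5$, the graphs of Section 3 are far larger than those of \cite{T4}. The proof of Theorem \ref{thm-targets} uses compactness and gives no explicit bound.

\begin{question}
Does Theorem \ref{thm-main} hold with $n^{O(n)}$ vertices? For fixed $K$, can the graphs in Theorem \ref{thm-targets}(ii) be chosen with $2^{n^{O(1)}}$ vertices?
\end{question}

\medskip
(2) By \cite{Zhu-frac}, the two factors of a $4$-colourable product cannot both have fractional chromatic number greater than $4$. The condition on $G$ alone can, however, be strengthened. The proof of Lemma \ref{lem-specker} uses nothing about fractional colourings beyond the existence of unit vectors satisfying (\ref{eq-vec}). So in Theorem \ref{thm-targets}(ii), and in particular for $K=K_4$, we may require $G$ to have vector chromatic number at least $n$.

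\medskip
(3) A graph $K$ is \emph{multiplicative} if $G\times H\to K$ implies $G\to K$ or $H\to K$. Taking $n>\chi(K)$ in Theorem \ref{thm-targets}, we see that no graph satisfying (i) is multiplicative. This covers the odd wheels, the Gr\"otzsch graph and every graph containing $K_4$. Tardif \cite{T-circ} proved that the circular cliques $K_{a/b}$ with $2\le a/b<4$ are multiplicative. The others contain $K_4$, so his list is complete.

Condition (i) is equivalent to the existence of a $\Z_2$-map from the $2$-sphere to the box complex $\mathrm{Hom}(K_2,K)$ (see \cite{STW}). By Lov\'asz's connectivity theorem \cite{Lovasz}, it holds for every Kneser graph of chromatic number at least $4$. So none of these graphs is multiplicative.

If $K$ does not satisfy (i), then $G\times H\to K$ forces one of the factors to be $2|V(K)|^2$-colourable. Deciding which of these graphs $K$ are multiplicative remains an open problem.

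\end{document}
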